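# Random fields create a Kosterlitz–Thouless phase in the Heisenberg model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the nearest-neighbour $O(n)$ model on $\mathbb Z^d$ in an i.i.d. random field confined to a $k$-dimensional subspace. For $k=n-2$, Crawford conjectured a Berezinskii–Kosterlitz–Thouless (BKT) transition when $d=2$ and long-range order when $d\ge3$. The basic case is the Heisenberg model in a uniaxial random field. We prove both statements. We also prove long-range order for $k=n-1$ in every $d\ge2$. The field need not be weak: the results hold for Gaussian fields of every variance. For nonzero fields with rotation-invariant support we find the exact threshold. The low-temperature phase exists if and only if the support meets the open ball of radius $4d$.

## 1. Introduction

### 1.1 The model

Let $d\ge2$, $k,m\ge1$ and $n=k+m$. A spin is a unit vector $\sigma_x=(u_x,v_x)\in\mathbb R^k\times\mathbb R^m$. Given fields $h_x\in\mathbb R^k$ and a finite set $\Lambda\subset\mathbb Z^d$ with nearest-neighbour edge set $E(\Lambda)$, put
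$$H_\Lambda(\sigma)=-\sum_{xy\in E(\Lambda)}\sigma_x\cdot\sigma_y-\sum_{x\in\Lambda}h_x\cdot u_x .$$
Let $\langle\cdot\rangle$ be the probability measure with density proportional to $e^{-\beta H_\Lambda}$ with respect to uniform measure. We study the transverse correlations
$$G_\Lambda(x,y)=\langle v_x\cdot v_y\rangle,\qquad G_-=\liminf_{\Lambda\uparrow\mathbb Z^d}G_\Lambda,\qquad G_+=\limsup_{\Lambda\uparrow\mathbb Z^d}G_\Lambda .$$
The limits run over all finite sets, ordered by inclusion. The symbols $\mathbb P,\mathbb E$ refer to the field. We write $\chi_x=(-1)^{x_1+\dots+x_d}$ and $\Delta f_x=\sum_{y\sim x}(f_y-f_x)$.

### 1.2 Previous results and the problem

Crawford [3] proved that a weak uniaxial random field orders the XY model ($k=m=1$) with Kac interactions in the direction perpendicular to the field. The nearest-neighbour XY model in a weak Gaussian field was treated by Crawford [5] for $d=3$ and by Crawford and Ruszel [6] for $d=2$. The extension to $m=1$ and general $k$, for weak fields and $d=2,3$, is stated with a proof sketch in [4]. Both [4] and [6] leave $d\ge4$ open. Feldman [8] studied ground states in strong fields, where order comes from rare regions.

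The proofs in [3, 5, 6] are Peierls arguments and need the remaining symmetry to be discrete. For $m\ge2$, Crawford [4, after Theorem 2] conjectured that ordering occurs if $d\ge3$, and that there is a BKT transition if $d=2$ and $m=2$. See also the physics discussion in [2]. To my knowledge neither statement has been proved for any field strength.

The closest rigorous result is by Garban and de Montgolfier [11], building on Dario and Garban [7]. They prove a BKT phase for the Heisenberg model with any deterministic easy-plane anisotropy. In their models the Hamiltonian explicitly favours the plane. Here the exchange is isotropic, and every field term pulls its spin out of the plane.

### 1.3 Results

Consider the following hypotheses.

* **(H1)** The $h_x$ are i.i.d., and the support of their law contains a sphere $\{|h|=a\}$ with $0<a<4d$.
* **(H2)** The $h_x$ are i.i.d., and the support contains $0$ and a sphere $\{|h|=a\}$ with $a>0$.
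* **(H3)** $k=1$ and $h_x=a\chi_x$ with $0<a<4d$.

For $k=1$ the sphere is $\{\pm a\}$. Every nondegenerate Gaussian law satisfies (H1), whatever its mean and covariance.

Let $g_K(x,y)$ be the infinite-volume two-point function, with free boundary conditions, of the pure Ising ($m=1$) or XY ($m=2$) model on $\mathbb Z^d$ at inverse temperature $K$.

**Theorem 1.** *Let $m\in\{1,2\}$ and assume one of (H1)–(H3). For every $K>0$ there are $\beta_0,c>0$ such that, for all $\beta\ge\beta_0$ and all $x,y$,*
$$\mathbb E\,G_-(x,y)\ge c\,g_K(x,y).\tag{1}$$
*If $|h_0|$ has a finite exponential moment, then for each $\beta\ge\beta_0$ there is $s\in(0,1]$ such that, for all $x,y$,*
$$\mathbb E\big[G_-(x,y)^{-s}\big]\le \frac1{c\,g_K(x,y)}.\tag{2}$$

**Corollary 2.** *Assume one of (H1)–(H3).*

*(a) (BKT transition.) Let $d=2$, $m=2$ and $\eta\in(0,1]$. For every large enough $\beta$ there are $c,C,\eta'>0$ such that*
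$$\mathbb E\,G_-(0,x)\ge c(1+|x|)^{-\eta},\qquad G_+(0,x)\le C(1+|x|)^{-\eta'}\ \text{ for every }h.$$
*If $|h_0|$ has a finite exponential moment, there is also a deterministic $\gamma<\infty$ such that almost surely*
$$\inf_x\,(1+|x|)^{\gamma}\,G_-(0,x)>0.$$
*For small $\beta$, $G_+$ decays exponentially.*

*(b) (Long-range order.) Let $m=2$ and $d\ge3$, or $m=1$ and $d\ge2$. For every large enough $\beta$ we have $\inf_{x,y}\mathbb E\,G_-(x,y)>0$. Moreover, almost surely there is an infinite-volume Gibbs state in which some $v_x$ has nonzero mean.*

**Theorem 3.** *Let $k,m\ge1$. If $|h_x|\ge4d$ for all $x$, then for all $\beta>0$ and all $\Lambda$,*
$$0\le G_\Lambda(x,y)\le\big(\tanh 6d\beta\big)^{\|x-y\|_1}.$$

These results give a dichotomy. Let $m\le2$, and suppose the field is i.i.d. with an $O(k)$-invariant support other than $\{0\}$.

* If the support meets $\{|h|<4d\}$, then (H1) or (H2) holds and Corollary 2 applies.
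* Otherwise transverse correlations decay exponentially at every positive temperature.

Under the substitution $\sigma_x\mapsto\chi_x\sigma_x$, case (H3) becomes the antiferromagnet in a uniform field. So the square-lattice Heisenberg antiferromagnet in a field $a>0$ has a BKT phase exactly when $a<8$. This phase was seen numerically by Landau and Binder [14].

The last theorem shows that order disappears at the threshold with an essential singularity. It is a positive-temperature counterpart of Feldman's ground-state picture.

**Theorem 4.** *Let $k=1$, and let $(m,d)$ be as in Corollary 2(b). Let the $h_x$ be independent and uniform on $\{\pm(4d-\varepsilon)\}$. There are $c,C>0$ such that, for all small $\varepsilon>0$,*
$$e^{-C\varepsilon^{-d/2}}\le\liminf_{\beta\to\infty}\liminf_{|z|\to\infty}\mathbb E\,G_-(0,z)\le\sup_\beta\limsup_{|z|\to\infty}\mathbb E\,G_+(0,z)\le e^{-c\varepsilon^{-d/2}}.$$

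Two limitations should be noted. The case $m\ge3$, $d\ge3$ of Crawford's conjecture is not settled here, because we use Ginibre's inequality. Also, $\beta_0$ comes from compactness, so we do not recover the quantitative weak-field estimates of [5, 6] for the XY model.

### 1.4 Method

We start from the key idea of [3]. The symmetry transverse to the field survives for every realization of the disorder. The field can therefore push spins into the transverse subspace but cannot prefer a direction inside it. One exploits this on "clean" blocks of the disorder.

In [3] the symmetry is used to reflect the interiors of contours. We integrate it out instead. There are three steps.

1. The variables $(u_x,|v_x|)$ behave locally like a model on a hemisphere, up to factors polynomial in $\beta$ (Section 3). No domain walls or vortices of the transverse direction remain to be controlled.
2. In a ground state of the hemisphere model, $|v|$ is positive everywhere or zero everywhere. One copy of a suitable finite field pattern forces the first alternative in a whole block, for every boundary condition (Section 4).
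3. A block of side $L$ is therefore dirty with probability $e^{-cL^d}$. Cutting a block out costs only a factor $e^{-CL^{d-1}}$, so dirty blocks are harmless (Section 5).

Conditioning on $u$, and deducing stochastic domination from ground states uniformly in the boundary condition, follows the scheme of [11]. Step 3 is a block version of the use of Wells' inequality in [7].

## 2. Quoted facts

On a finite graph with couplings $J_{xy}\ge0$, let
$$Z(J)=\int e^{\sum J_{xy}\tau_x\cdot\tau_y}\,d\tau,$$
where $d\tau$ is the product of uniform probability measures on $S^{m-1}$. Let $g_{xy}(J)$ be the corresponding expectation of $\tau_x\cdot\tau_y$. Expanding the exponential shows that $g_{xy}(J)\ge0$ for every $m$.

**(G) Ginibre's inequality [13].** Let $m\le2$, and add finitely many uniform variables $\zeta_i\in\{\pm1\}$. Call $(\prod_{i\in A}\zeta_i)\,\tau_x\cdot\tau_y$ a monomial, where $A$ may be empty. Suppose the Gibbs weight is the exponential of a nonnegative combination of monomials. Then the expectation of each monomial is nondecreasing in each coefficient.

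In particular $g_{xy}(J)$ is nondecreasing in $J$. The two-point function $g_{K,V}$ with coupling $K$ on $E(V)$ increases to $g_K$ as $V\uparrow\mathbb Z^d$.

**(P1)** If $m=1$ and $d\ge2$, or $m=2$ and $d\ge3$, then $\inf_{x,y}g_K(x,y)\to1$ as $K\to\infty$. For $m=1$ this is Peierls' theorem. For $m=2$ see [9], and [12] for free boundary conditions.

**(P2)** Let $m=d=2$. For every $\eta>0$ there are $K,c>0$ with $g_K(0,x)\ge c(1+|x|)^{-\eta}$ [10]. For every $K$, the function $g_K$ decays at least like a power [16]. For small $K$ it decays exponentially.

We also use Harris' inequality and the usual sequential coupling criterion. It says that if a random $T\in\{0,1\}^I$ satisfies $P(T_i=1\mid T_j,\,j\ne i)\ge p_i$ for all $i$, then $T$ stochastically dominates independent Bernoulli$(p_i)$ variables. The same holds with both inequalities reversed.

## 3. Folding onto a hemisphere

Write $v_x=r_x\tau_x$ with $r_x=|v_x|$, and set
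$$\omega_x=(u_x,r_x)\in S_+:=\{(u,r)\in\mathbb R^k\times[0,\infty):|u|^2+r^2=1\}.$$
Under uniform measure, $\tau_x$ is uniform on $S^{m-1}$ and independent of $\omega_x$. The law $\kappa$ of $\omega_x$ has full support in $S_+$.

Under $\langle\cdot\rangle$, conditionally on $\omega$, the $\tau_x$ form the model of Section 2 with couplings $J_{xy}(\omega)=\beta r_xr_y$. Hence
$$\langle v_x\cdot v_y\mid\omega\rangle=r_xr_y\,g_{xy}(J(\omega))\ge0.\tag{3}$$

Let $B$ be a cube, $\partial B$ its outer vertex boundary, and $E_B$ the set of edges with at least one endpoint in $B$. For $b\in S_+^{\partial B}$ and $\omega\in S_+^B$, define
$$H_B(\omega\mid b,h)=-\sum_{xy\in E_B}\omega_x\cdot\omega_y-\sum_{x\in B}h_x\cdot u_x,\qquad \omega=b\text{ on }\partial B.$$
Let $\mu_B^{b,h}$ be the probability measure proportional to $e^{-\beta H_B(\cdot\mid b,h)}\kappa^{\otimes B}$.

**Lemma 5.** *Let $m\le2$ and $B\cup\partial B\subset\Lambda$. The conditional law of $\omega_B$ given $\omega_{\Lambda\setminus B}$ is at most*
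$$\big(C\sqrt{1+\beta}\,\big)^{|E_B|}\,\mu_B^{\omega_{\partial B},h},$$
*where $C$ is an absolute constant.*

*Proof.* We have $\sigma_x\cdot\sigma_y=\omega_x\cdot\omega_y-r_xr_y(1-\tau_x\cdot\tau_y)$. So the conditional law has density proportional to $W(J(\omega))$ with respect to $\mu_B^{\omega_{\partial B},h}$, where
$$W(J)=\int\prod_{xy\in E(\Lambda)}e^{-J_{xy}(1-\tau_x\cdot\tau_y)}\,d\tau .$$
Let $J^0$ be $J$ with the couplings on $E_B$ set to zero. It does not depend on $\omega_B$, and $W(J)\le W(J^0)$.

For a lower bound, view $S^{m-1}$ as a subgroup of the complex unit circle. Each factor in $W$ is a function of $\tau_x\bar\tau_y$ with nonnegative Fourier coefficients. Expanding all factors writes $W(J)$ as a sum of nonnegative terms. Keep only the terms that use the zeroth coefficient on every edge of $E_B$. Since $J_{xy}\le\beta$, this gives
$$W(J)\ge w^{|E_B|}W(J^0),\qquad w=\int_{S^{m-1}} e^{-\beta(1-\operatorname{Re}\tau)}d\tau\ge\frac1{C\sqrt{1+\beta}}.$$
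The normalized density is therefore at most $w^{-|E_B|}$. ∎

## 4. Field patterns that force a transverse component

Call $h\in(\mathbb R^k)^B$ **canting** if, for every $b$, every minimizer of $H_B(\cdot\mid b,h)$ has $r_x>0$ for all $x\in B$. We identify $\mathbb R^k$ with $\mathbb R^k\times\{0\}\subset\mathbb R^{k+1}$ and write $e_1,\dots,e_{k+1}$ for the standard basis.

A minimizer maximizes $F_x\cdot\omega_x$ at each $x\in B$, where $F_x=h_x+\sum_{y\sim x}\omega_y$. The last coordinate of $F_x$ is nonnegative, so
$$F_x=\lambda_x\omega_x\ \text{ with }\lambda_x=|F_x|,\qquad\text{and in particular}\qquad\sum_{y\sim x}r_y=\lambda_xr_x.\tag{4}$$

**Lemma 6.**

*(a) A minimizer has either $r>0$ on $B$, or $r=0$ on $B\cup\partial B$.*

*(b) If $h$ is canting on a subcube of $B$, then it is canting on $B$.*

*(c) The set of canting fields on $B$ is open.*

*(d) Let $\mathcal C$ be a nonempty compact set of canting fields on $B$. Let $\delta_0$ be the infimum of $\min_Br$ over all $h\in\mathcal C$, all $b$ and all minimizers. Then $\delta_0>0$. If $m\le2$ and $0<\delta<\delta_0$, then*
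$$\big\langle\mathbf 1\{\min\nolimits_Br<\delta\}\,\big|\,\omega_{\Lambda\setminus B}\big\rangle\longrightarrow0\qquad(\beta\to\infty).$$
*The convergence is uniform in $\Lambda\supset B\cup\partial B$, in $\omega_{\Lambda\setminus B}$, and in all fields with $h_B\in\mathcal C$.*

*Proof.* (a) By (4), if $r_x=0$ at some $x\in B$, then $r$ vanishes at all neighbours of $x$. Now use that $B$ is connected.

(b) A minimizer restricts to a minimizer on the subcube, with the induced boundary condition. Apply (a).

(c) Consider the triples $(h,b,\omega)$ for which $\omega$ is a minimizer with $\min_Br=0$. They form a closed set. Since $(b,\omega)$ ranges over a compact space, its projection to $h$ is closed.

(d) The excess energy $\mathcal E=H_B-\min_\omega H_B$ is continuous on the compact set of triples with $h\in\mathcal C$. Its zero set is compact, which gives $\delta_0>0$. Likewise there is $\gamma>0$ such that $\mathcal E\ge2\gamma$ whenever $\min_Br\le\delta$.

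The function $H_B$ is uniformly Lipschitz in $\omega$. So for each $h\in\mathcal C$ and each $b$, the set $\{\omega:\mathcal E\le\gamma\}$ contains a ball of fixed radius. Its $\kappa^{\otimes B}$-measure is therefore at least some fixed $c>0$. Hence
$$\mu_B^{b,h}(\min\nolimits_Br<\delta)\le c^{-1}e^{-\beta\gamma}.$$
This beats the polynomial factor in Lemma 5. ∎

The next lemma produces canting fields.

**Lemma 7.** *Let $\omega^*:\mathbb Z^d\to S_+$ and $h^*:\mathbb Z^d\to\mathbb R^k$ have period $p$ in each coordinate. Suppose that $r^*_x>0$ for all $x$, that the vectors $\omega^*_x$ span $\mathbb R^{k+1}$, and that*
$$h^*_x+\sum_{y\sim x}\omega^*_y=\lambda_x\omega^*_x\tag{5}$$
*for some numbers $\lambda_x$. Then $h^*$ is canting on $B=[0,\ell)^d$ for every large enough multiple $\ell$ of $p$.*

*Proof.* Let $H^{\rm per}$ be the energy in the field $h^*$ when $B$ is viewed as a torus. For $\omega\in S_+^B$, put $w=\omega-\omega^*$ and $z_x=w_x/r^*_x$.

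Both $\omega_x$ and $\omega^*_x$ are unit vectors, so $2\omega_x^*\cdot w_x=-|w_x|^2$. Using (5), and then its last coordinate $\lambda_xr_x^*=\sum_{y\sim x}r_y^*$, we get
$$H^{\rm per}(\omega)-H^{\rm per}(\omega^*)=\frac12\sum_x\lambda_x|w_x|^2-\sum_{xy}w_x\cdot w_y=\frac12\sum_{xy}r^*_xr^*_y\,|z_x-z_y|^2.\tag{6}$$
For every $b$ we have $|H_B(\cdot\mid b,h^*)-H^{\rm per}|\le3d\ell^{d-1}$. So for a minimizer of $H_B$, the right side of (6) is at most $6d\ell^{d-1}$.

We claim that $z$ cannot be constant on a period cell on which $r=0$. Suppose $z\equiv\bar z$ on such a cell. Then $\bar z\cdot e_{k+1}=-1$. The identity $|\omega_x^*+r_x^*\bar z|^2=1$ gives
$$\big(2\bar z+|\bar z|^2e_{k+1}\big)\cdot\omega^*_x=0$$
throughout the cell. By the spanning assumption, $2\bar z+|\bar z|^2e_{k+1}=0$. The first $k$ coordinates force $\bar z=-e_{k+1}$. The last coordinate then reads $-2+1=0$, which proves the claim.

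By compactness, the edges inside such a cell contribute at least a fixed $c>0$ to (6). If a minimizer had $r=0$ on $B$, we would get $c(\ell/p)^d\le6d\ell^{d-1}$. This fails for large $\ell$. Lemma 6(a) finishes the proof. ∎

**Lemma 8.** *A pair $(\omega^*,h^*)$ as in Lemma 7 exists with*

*(i) $|h^*_x|=a$ for all $x$, if $0<a<4d$. For $k=1$ one can take $h^*=a\chi$.*

*(ii) $|h^*_x|\in\{0,a\}$ for all $x$, for any given $a>0$.*

*Proof.* (i) Let $j=\lfloor k/2\rfloor$. Choose distinct rational multiples $\alpha_1,\dots,\alpha_j\in(0,\pi)$ of $\pi$, so small that $4d-2+2\cos\alpha_i>a$. Define $\psi_x\in\mathbb R^k$ by
$$\psi_x=\chi_x\big(\cos\alpha_1x_1,\ \sin\alpha_1x_1,\ \dots,\ \cos\alpha_jx_1,\ \sin\alpha_jx_1,\ 1\big),$$
omitting the last entry when $k$ is even.

The operator $-\Delta$ multiplies the $i$-th pair of coordinates by $4d-2+2\cos\alpha_i$. It multiplies the unpaired coordinate by $4d$. So $|\psi_x|$ and $|\Delta\psi_x|$ are constant in $x$, and $|\Delta\psi|>a|\psi|$. Set
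$$u^*=\frac{a\psi}{|\Delta\psi|},\qquad r^*=\sqrt{1-|u^*|^2},\qquad h^*=-\Delta u^*.$$
Then $r^*$ is a positive constant, $|h^*|=a$, and (5) holds with $\lambda_x=2d$.

The coordinates of $u^*$ are linearly independent functions of $x$. They change sign under a unit shift of $x_2$, while $r^*$ does not. So all $k+1$ coordinates of $\omega^*$ are linearly independent functions, which is the spanning condition.

(ii) Where $\chi_x=1$, set $h_x^*=0$ and $\omega^*_x=e_{k+1}$. Where $\chi_x=-1$, set
$$h_x^*=a\,(-1)^{x_1}\prod_{i=3}^d(-1)^{\lfloor x_i/2\rfloor}\;e_{j(x_1+x_2)},\qquad\omega_x^*=\frac{h_x^*+2d\,e_{k+1}}{\sqrt{a^2+4d^2}},$$
where $j(t)=1+(\lfloor t/2\rfloor\bmod k)$. Periodicity, positivity of $r^*$ and spanning are clear, as is (5) at sites with $\chi_x=-1$.

At a site with $\chi_x=1$, equation (5) requires $\sum_{y\sim x}h_y^*=0$. The forward neighbours in directions 1 and 2 cancel each other, and so do the backward ones. The two neighbours in each direction $i\ge3$ also cancel. ∎

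**Proposition 9.** *Under any of (H1)–(H3) there are an even $\ell$ and $c>0$ such that, for every multiple $L$ of $\ell$,*
$$\mathbb P\big(h\text{ is not canting on }[0,L)^d\big)\le e^{-cL^d}.$$

*Proof.* Lemmas 7 and 8 give an even $\ell$ and a canting field on $[0,\ell)^d$ that lies in the support of the law of $h$ on that cube. By Lemma 6(c), $h$ is canting there with positive probability. The cube $[0,L)^d$ contains $(L/\ell)^d$ disjoint translates of that cube, carrying independent and identically distributed fields. Apply Lemma 6(b). ∎

## 5. Proof of the averaged bound (1)

**Parameters.** Fix $K>0$. For a multiple $L$ of $\ell$, set
$$q=\big(1+e^{8dKL^{d-1}}\big)^{-1}\le\tfrac12 .$$
By Proposition 9 we can fix $L$ so large that $h$ fails to be canting on $[0,L)^d$ with probability less than $q/2$. By inner regularity, there is a compact set $\mathcal C$ of canting fields with
$$\mathbb P\big(h_{[0,L)^d}\notin\mathcal C\big)<q/2.\tag{7}$$
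Take $\delta\in(0,\delta_0)$ as in Lemma 6(d). Choose $\beta_0\ge4K/\delta^2$ so that the conditional probability in that lemma is at most $q/2$ for all $\beta\ge\beta_0$. From now on $\beta\ge\beta_0$.

Let $B_i=Li+[0,L)^d$ for $i\in\mathbb Z^d$. Call $B_i$ **clean**, and set $\Xi_i=1$, if the field on $B_i$ is a translate of a member of $\mathcal C$. Otherwise set $\Xi_i=0$.

**A diluted reference model.** Fix $x,y$ and a finite set $I\subset\mathbb Z^d$ such that $V=\bigcup_{i\in I}B_i$ contains both points. Let $i(x),i(y)$ be the indices of their blocks. For $t\in\{0,1\}^I$, define couplings $J^t$ on $E(V)$ as follows:

* an edge inside a block has coupling $K$;
* an edge between distinct blocks $B_i$ and $B_j$ has coupling $4Kt_it_j$.

Put
$$\Phi(t)=t_{i(x)}\,t_{i(y)}\,g_{xy}(J^t)\in[0,1].$$
By (G), $\Phi$ is increasing. Let $E_p$ denote expectation when the coordinates of $t$ are independent and equal to $0$ with probability $p$.

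**Lemma 10.** $E_q\Phi\ge(1-q)^2g_{K,V}(x,y)$.

*Proof.* Let $P^*$ be the law on $\{0,1\}^I$ proportional to $Z(J^t)$, and write $t_i=(1+\zeta_i)/2$. Then $E^*g_{xy}(J^t)$ is the expectation of $\tau_x\cdot\tau_y$ in a joint system $(\tau,\zeta)$. Its couplings between blocks are $K(1+\zeta_i+\zeta_j+\zeta_i\zeta_j)$. By (G), deleting all terms that contain a $\zeta$ can only lower this expectation. So
$$E^*g_{xy}(J^t)\ge g_{K,V}(x,y).$$

Changing $t_i$ changes at most $2dL^{d-1}$ couplings, each by at most $4K$. It therefore changes $Z(J^t)$ by a factor of at most $e^{8dKL^{d-1}}$. Hence $P^*(t_i=0\mid t_j,\,j\ne i)\ge q$. So the product measure dominates $P^*$, and $E_q\,g_{xy}(J^t)\ge g_{K,V}(x,y)$. Harris' inequality now gives the claim. ∎

**Comparison with the true model.** Let $\Lambda$ contain $V$ and all its neighbours, and put $T_i=\mathbf 1\{\min_{B_i}r\ge\delta\}$ for $i\in I$.

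On every edge whose endpoints both lie in blocks with $T_i=1$, we have $J(\omega)\ge\beta\delta^2\ge4K$. In $J^T$, the blocks with $T_i=0$ are disconnected from all other blocks. Their internal couplings therefore do not affect $\Phi(T)$. By (G),
$$g_{xy}(J(\omega))\ge\Phi(T),\qquad r_xr_y\,g_{xy}(J(\omega))\ge\delta^2\Phi(T).$$

For fixed $h$, our choice of $\beta_0$ gives $\langle T_i\mid T_j,\,j\ne i\rangle\ge(1-q/2)\,\Xi_i$. So $T$ dominates the coordinatewise product $\Xi\xi$, where the $\xi_i$ are independent Bernoulli$(1-q/2)$ variables.

Define $\Psi(t)=E_\xi\Phi(t\xi)$. It is increasing and takes values in $[0,1]$. Using (3), we obtain for **every** field $h$
$$\big\langle g_{xy}(J(\omega))\big\rangle\ge\Psi(\Xi),\qquad G_-(x,y)\ge\delta^2\,\Psi(\Xi).\tag{8}$$
By (7), the inequality $(1-q/2)^2\ge1-q$, and Lemma 10,
$$\mathbb E\,\Psi(\Xi)\ge E_{q/2}\Psi\ge E_q\Phi\ge(1-q)^2g_{K,V}(x,y).\tag{9}$$
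Letting $V\uparrow\mathbb Z^d$ proves (1) with $c=\delta^2/4$. ∎

## 6. The quenched bound (2) and Corollary 2

We need an inequality for product measures. Its proof follows the tensorization argument for Maurey's property $(\tau)$ [15].

**Lemma 11.** *Let $p\in(0,1)$. Let $(\Xi_i,X_i)_{i\in I}$ be finitely many independent pairs with $\Xi_i\in\{0,1\}$, $X_i\ge1$ and $\mathbb E[X_i\mathbf 1_{\Xi_i=0}]\le p$. For an increasing function $f\ge0$ on $\{0,1\}^I$, set*
$$\tilde f=\max_{t\ge\Xi}\ f(t)\prod_{i:\,t_i>\Xi_i}X_i^{-1}.$$
*Then $\mathbb E[1/\tilde f]\le1/E_pf$.*

*Proof.* By monotone convergence we may assume $f>0$.

Suppose $|I|=1$, and normalize so that $f(1)=1$ and $f(0)=\varphi\le1$. If $\Xi=1$, then $1/\tilde f=1$. If $\Xi=0$, then $1/\tilde f=\min(1/\varphi,X)\le1+(1-\varphi)X$. Hence
$$\mathbb E[1/\tilde f]\le1+p(1-\varphi)\le\frac1{1-p(1-\varphi)}=\frac1{E_pf}.$$

For the induction step, let $f_0,f_1$ be the sections of $f$ at a coordinate $i$, and let $a_0\le a_1$ be their $E_p$-means. If $\Xi_i=1$, then $\tilde f=\tilde f_1$. If $\Xi_i=0$, then $\tilde f=\max(\tilde f_0,\tilde f_1/X_i)$.

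By induction, $\mathbb E[1/\tilde f\mid\Xi_i,X_i]$ is at most $1/a_1$ in the first case, and at most $\min(1/a_0,X_i/a_1)$ in the second. Apply the case $|I|=1$ to the function with values $a_0,a_1$. ∎

**Proof of (2).** By (3), $G_\Lambda(x,y)$ is a ratio of two integrals over $\omega$ with nonnegative integrands. The field enters both only through the factor $e^{\beta\sum h_z\cdot u_z}$. So if $h$ and $h'$ differ at finitely many sites,
$$G_-^h(x,y)\ge e^{-2\beta\sum_z|h_z-h'_z|}\,G_-^{h'}(x,y).\tag{10}$$

Fix $h^\circ\in\mathcal C$, extend it periodically, and put
$$X_i=\exp\Big(2\beta s\sum_{z\in B_i}|h_z-h_z^\circ|\Big).$$
By (7), the exponential moment and dominated convergence, there is $s\in(0,1]$ with $\mathbb E[X_i\mathbf 1_{\Xi_i=0}]\le q/2$. This $s$ does not depend on $x$, $y$ or $I$.

Given $t\ge\Xi$, let $h'$ equal $h^\circ$ on the blocks with $t_i>\Xi_i$, and equal $h$ elsewhere. Apply (8) to $h'$, then (10), and use $\Psi^s\ge\Psi$. Maximizing over $t$ gives
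$$G_-(x,y)^s\ge\delta^2\,\tilde\Psi.$$
Lemma 11 and (9) yield $\mathbb E[G_-(x,y)^{-s}]\le4\delta^{-2}/g_{K,V}(x,y)$. Letting $V\uparrow\mathbb Z^d$ completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** (a) By (3) and (G), $G_+\le g_\beta$ for every $h$. So the upper bounds follow from (P2). The averaged lower bound follows from (1) and (P2).

Under the moment assumption, (2) gives
$$\mathbb E\sum_{x\in\mathbb Z^2}(1+|x|)^{-4}\,G_-(0,x)^{-s}<\infty .$$
The sum is therefore almost surely finite. This gives the almost sure bound with $\gamma=4/s$.

(b) The first claim follows from (1) and (P1). Since $G_-\le1$, the reverse Fatou lemma shows that $\limsup_{|y|\to\infty}G_-(0,y)>0$ with positive probability. By ergodicity (trivially under (H3)), almost surely some $x$ satisfies $\limsup_{|y|\to\infty}G_-(x,y)>0$.

Fix such $h$ and $x$. Let $\mu$ be a subsequential limit of the finite-volume states. It is a Gibbs state, and $\mu(v_x\cdot v_y)\ge G_-(x,y)$.

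Suppose the conditional mean of $v_x$ given the tail $\sigma$-field vanished $\mu$-almost surely. Backward martingale convergence would then give $\mu(v_x\cdot v_y)\to0$ as $|y|\to\infty$, a contradiction. So $v_x$ has nonzero mean in some extremal component of $\mu$. ∎

## 7. Strong fields: proof of Theorem 3

We use a local Ward identity, in the spirit of Aizenman and Simon [1]. Put
$$\hat h_x=\frac{h_x}{|h_x|},\qquad\hat u_x=\hat h_x\cdot u_x,\qquad A_x=|h_x|+\sum_{y\sim x}\hat h_x\cdot u_y .$$
Sums run over neighbours in $\Lambda$. Note that $|h_x|-2d\le A_x\le|h_x|+2d$.

Let $z\ne x$. Rotating $\sigma_x$ in the plane of the coordinates $(\hat u_x,v_x^j)$ preserves uniform measure. Differentiate $\int v_z^j\,e^{-\beta H_\Lambda}$ along this rotation and sum over $j$. The result is
$$\langle A_x\,v_x\cdot v_z\rangle=\sum_{y\sim x}\langle\hat u_x\,v_y\cdot v_z\rangle.\tag{11}$$

The Gibbs weight is $e^{\beta A_x\hat u_x}$ times a factor that is invariant under the reflection $\hat u_x\mapsto-\hat u_x$. Averaging over this reflection gives, for any sites $y,z$,
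$$\langle\hat u_x\,v_y\cdot v_z\rangle=\big\langle|\hat u_x|\tanh(\beta A_x|\hat u_x|)\ v_y\cdot v_z\big\rangle.\tag{12}$$

By (3), a function of $\omega$ that multiplies $v_y\cdot v_z$ inside $\langle\cdot\rangle$ may be bounded pointwise. So (11) and (12) give
$$G_\Lambda(x,z)\le\vartheta(|h_x|)\,\frac1{2d}\sum_{y\sim x}G_\Lambda(y,z),\qquad\vartheta(a)=\frac{2d\tanh(\beta(a+2d))}{a-2d}.$$
Both $\tanh(\beta(a+2d))/(a+2d)$ and $(a+2d)/(a-2d)$ decrease on $a>2d$. Hence $\vartheta(|h_x|)\le\vartheta(4d)=\tanh6d\beta$. Iterate $\|x-z\|_1$ times and use $0\le G_\Lambda\le1$. ∎

## 8. Near the threshold: proof of Theorem 4

Let $a=4d-\varepsilon$, with $\varepsilon\le1$ small. In this section, constants depend only on $d$.

### Upper bound

This is a Lifshitz-tail argument. Let $N_x$ be the number of neighbours $y$ of $x$ with $h_y=h_x$. For such a neighbour, $\hat h_x\cdot u_y=\hat u_y$. Since $A_y>0$, identity (12) at the site $y$ gives $\langle\hat u_y\,v_x\cdot v_z\rangle\ge0$.

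Put $f=G_\Lambda(\cdot,z)\in[0,1]$. Then (11) gives $(a-2d+N_x)f_x\le\sum_{y\sim x}f_y$. Equivalently,
$$(-\Delta+N)f\le\varepsilon f\tag{13}$$
at every $x\ne z$ in $\Lambda$ whose neighbours all lie in $\Lambda$.

Tile $\mathbb Z^d$ by cubes of even side $\ell$, and tile each cube by dominoes. Call a cube *regular* if at least a quarter of its dominoes carry two equal fields. By Hoeffding's inequality, a cube is irregular with probability at most $e^{-\ell^d/16}$.

In a regular cube $Q$ we have $N\ge1$ on at least a quarter of the sites. The Poincaré inequality then gives, for every function $\phi$,
$$\sum_Q\phi^2\le C_1\ell^2\Big(\sum_{xy\in E(Q)}(\phi_x-\phi_y)^2+\sum_QN\phi^2\Big).\tag{14}$$
Let $\ell$ be the largest even integer with $C_1\ell^2\le1/(2\varepsilon)$. Set $w=\lceil\sqrt{2d/\varepsilon}\,\rceil$ and $R=w\ell^d$.

Suppose that all cubes meeting $[-R,R]^d$ are regular, that $\|z\|_\infty>R$, and that $\Lambda\supset[-R-1,R+1]^d$. For any $\psi$ supported in $[-R,R]^d$,
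$$\sum_{xy}(\psi_xf_x-\psi_yf_y)^2=\sum_x\psi_x^2f_x(-\Delta f)_x+\sum_{xy}(\psi_x-\psi_y)^2f_xf_y .$$
Sum (14) over the cubes with $\phi=\psi f$, and use this identity and (13). This gives
$$\varepsilon\sum_x\psi_x^2f_x^2\le\sum_{xy}(\psi_x-\psi_y)^2f_xf_y .$$

Let $S(j)=\sum_{\|x\|_\infty\le j}f_x^2$. For $j+w\le R$, take $\psi=1$ on $\{\|x\|_\infty\le j\}$, decreasing linearly to $0$ at radius $j+w$. We obtain
$$\varepsilon S(j)\le d\,w^{-2}S(j+w)\le\tfrac\varepsilon2S(j+w).$$
Iterating gives $f_0^2\le2^{-\ell^d}(2R+1)^d$. Therefore, for all $\beta$ and all $\|z\|_\infty>R$,
$$\mathbb E\,G_+(0,z)\le(2R+1)^d\big(2^{-\ell^d/2}+e^{-\ell^d/16}\big)\le e^{-c\varepsilon^{-d/2}}.$$

### Lower bound

Take a cube $D\ni0$ of side $O(\varepsilon^{-1/2})$ on which the lowest Dirichlet eigenvalue $\lambda_D$ of $-\Delta$ is less than $\varepsilon/2$. Let $\phi>0$ be the corresponding eigenfunction, extended by zero. Let $B$ be the cube obtained by adding one layer to $D$.

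Suppose $h=a\chi$ on $B$. Let $\omega$ be a minimizer of $H_B$ for some boundary condition, and put $\rho=\max_Br$. We claim that
$$\rho^2>\frac{\varepsilon}{8d^2}.$$

Since $a>2d$, equation (4) shows that $u_x$ has sign $\chi_x$ on $B$. For $x\in D$, the first coordinate of $F_x$ therefore has modulus
$$a-\sum_{y\sim x}|u_y|\in[\,2d-\varepsilon,\ 2d-\varepsilon+2d\rho^2\,].$$
The second coordinate is at most $2d\rho$. Hence $\lambda_x\le2d-\varepsilon+4d^2\rho^2$ on $D$.

If the claim failed, (4) would give $-\Delta r\ge\frac\varepsilon2r$ on $D$. Pairing with $\phi$ and using $r\ge0$ on $\partial D$ gives $\frac\varepsilon2\sum\phi r\le\lambda_D\sum\phi r$. So $r=0$ on $D$, and hence on $B$ by Lemma 6(a). In particular $\lambda_x=2d-\varepsilon$ on $D$.

Now replace $\omega_x$ on $D$ by $\big(\chi_x\sqrt{1-\alpha^2\phi_x^2},\ \alpha\phi_x\big)$. By the expansion used for the first equality in (6), the energy changes by
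$$\tfrac12\alpha^2(\lambda_D-\varepsilon)\sum\phi^2+O(\alpha^3).$$
This is negative for small $\alpha>0$, contradicting minimality. The claim follows.

Since $\lambda_x\le6d$, equation (4) gives $r_x\ge r_y/(6d)$ for neighbours $x,y\in B$. Combining this with the claim, every minimizer has
$$\min\nolimits_Br>\delta_1:=e^{-C\varepsilon^{-1/2}}.$$
So Lemma 6(d) applies on $B$ to the one-point set $\{a\chi\}$, with $\delta=\delta_1$.

Let $\mathcal A_z$ be the event that $B$ carries this pattern and $B+z$ carries its translate. For large $|z|$ it has probability $\pi_0=4^{-|B|}$.

By (P1), choose $K$ so large that $(1-e^{-8dK})^2\inf_{x,y}g_K(x,y)\ge1-\pi_0/2$. Run Section 5 with this $K$ and with $(x,y)=(0,z)$, noting that $q\le e^{-8dK}$. We have
$$r_0r_z\,g_{0z}(J(\omega))\ge\delta_1^2\Big(g_{0z}(J(\omega))-\mathbf 1_{r_0<\delta_1}-\mathbf 1_{r_z<\delta_1}\Big).$$
By (8) and Lemma 6(d), it follows that
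$$G_-(0,z)\ge\delta_1^2\,\mathbf 1_{\mathcal A_z}\big(\Psi(\Xi)-o(1)\big),$$
where $o(1)\to0$ as $\beta\to\infty$, uniformly in $z$, $h$ and $V$.

Since $\Psi\le1$, we have $\mathbf 1_{\mathcal A_z}\Psi\ge\mathbf 1_{\mathcal A_z}-(1-\Psi)$. Take expectations, use (9), and let $V\uparrow\mathbb Z^d$. For large $|z|$ this gives
$$\mathbb E\,G_-(0,z)\ge\delta_1^2\big(\pi_0/2-o(1)\big).$$
Since $|B|=O(\varepsilon^{-d/2})$, this is the required lower bound. ∎
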